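\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Abar}{\overline{\mathcal{A}}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\bull}{\bullet}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
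\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\taut}{taut}

\begin{document}

\title[Cycles of small dimension on $\A_g$]{Eisenstein series and cycles of
small dimension on the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{The tautological ring} \label{taut}
Let $\A_g$ be the moduli stack of complex principally polarized abelian
varieties of dimension $g$, and let $D=g(g+1)/2$ be its dimension. The Chern
classes $\lambda_i$ of the Hodge bundle generate the tautological subring
$R^\bull(\A_g)$ of the rational Chow ring. Van der Geer \cite{vdG} proved
that the relations among them are generated by
$$
(1+\lambda_1+\dots+\lambda_g)(1-\lambda_1+\dots+(-1)^g\lambda_g)=1 , \qquad
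\lambda_g=0 .
$$
The square-free monomials in $\lambda_1,\dots,\lambda_{g-1}$ are a basis. In
particular, a tautological cycle of dimension less than $g$ vanishes, and one
of dimension $g$ is a multiple of $\lambda_1\dots\lambda_{g-1}$.

Let $\Abar_g$ be a smooth projective toroidal compactification. Canning,
Molcho, Oprea and Pandharipande \cite{CMOP} showed that $\lambda_g$ vanishes
on its boundary. The pairing
\begin{equation} \label{pairing}
(y_1,y_2) \longmapsto \int_{\Abar_g} \bar{y}_1 \bar{y}_2 \lambda_g
\end{equation}
is therefore independent of the extensions $\bar{y}_i$ of the cycles $y_i$.
It is perfect on $R^\bull(\A_g)$, and so assigns to each cycle $Z$ a
tautological projection $\taut(Z)$. A cohomology class on $\Abar_g$ which
vanishes on $\A_g$ is pushed forward from a resolution of the boundary
\cite{D}, so \eqref{pairing} depends only on the cohomology classes of the
$y_i$. Thus $R^\bull(\A_g)$ embeds in $H^\bull(\A_g,\Q)$, and if the
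cohomology class of $Z$ is tautological, it equals $\taut(Z)$.

Not every cycle is tautological. Canning, Oprea and Pandharipande \cite{COP}
proved that $[\A_1\times\A_{g-1}]$ is not tautological in the Chow ring if
$g=6$, and Iribar L\'opez \cite{I} proved the same for $g=12$ and for even
$g\ge16$. On the other hand, it is speculated in \cite{COP} that the
$g$-dimensional cycle $[\A_1\times\dots\times\A_1]$ is tautological; see
also Question~A of \cite{CMOP}. In this paper, we determine the dimension up
to which \emph{every} cycle on $\A_g$ is tautological in cohomology, for all
$g\ge13$.

\subsection{Pure cohomology}
The class of a cycle of dimension $d$ lies in $P_{2d}$, where
$$
P_k = W_{2D-k}H^{2D-k}(\A_g,\Q) = \operatorname{im} \bigl(
H^{2D-k}(\Abar_g,\Q) \to H^{2D-k}(\A_g,\Q) \bigr) .
$$
This space is a quotient of the intersection cohomology of the Satake
compactification $\A_g^*$, which Ta\"ibi has described by means of Arthur's
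classification \cite[Appendix]{HT}. His results show that $P_k=0$ for
$k<2g-2$. They do not determine $P_k$ beyond this range: each eigenform of
weight $2g$ for $\SL_2(\Z)$ contributes non-tautological classes to
$IH^{2D-k}(\A_g^*)$ for $k=2g-2,2g,\dots$, and one must decide which of these
survive on restriction to $\A_g$.

These classes are represented by residues of Eisenstein series. The survival
of such classes has been studied by Harder \cite{H} in rank one, by Franke
\cite{F} for the trivial representation, and by Rohlfs and Speh \cite{RS} in
the extreme degrees in which a residual representation has cohomology. We
need the intermediate degrees. Our main tool, Theorem~\ref{euler}, extends the
relation $\lambda_g=0$ from the trivial representation to a large class of
residual representations. Its proof uses Harder's device of differentiating an
Eisenstein series at a pole. The residues involved are of a kind studied by
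M{\oe}glin \cite{M}; we prove what we need about them.

\subsection{Cycles of dimension at most $2g-3$}
Theorems \ref{main} and \ref{sharp} below give the following result.

\begin{theorem*}
If $k\le2g$, or if $k<\min\bigl(4g-4,\tfrac14g(g+2)\bigr)$, then every class
in $P_k$ is tautological. In particular, for $g\ge13$,
$$
[Z] = \taut(Z) \in H^\bull(\A_g,\Q)
$$
for every algebraic cycle $Z$ of dimension at most $2g-3$. This bound is
sharp: for $g=6$ and for $g\ge8$, the cohomology class of the
$(2g-2)$-dimensional cycle
$$
[\A_1\times\A_{g-1}] \, \lambda_1 \dots \lambda_{g-3}
$$
is not tautological.
\end{theorem*}

For $g\le5$, all of the pure cohomology is tautological \cite{HT}, and for
$g=6$ we determine it completely (Corollary \ref{six}). For larger $g$, the
theorem applies to cycles up to the following dimensions; we do not claim that
the first six values are optimal.
$$
\begin{array}{|c||c|c|c|c|c|c|c|} \hline
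g & 7 & 8 & 9 & 10 & 11 & 12 & \ge13 \\ \hline
\dim Z & 7 & 9 & 12 & 14 & 17 & 20 & 2g-3 \\ \hline
\end{array}
$$

The first part of the theorem relies on Arthur's classification \cite{A}, in
the form recalled in Section \ref{arthur}, while the proof of sharpness is
independent of it. Our method says nothing about the homologically trivial
part of the Chow ring.

\subsection{Cycles of dimension at most $g$}
The case $k\le2g$ holds for every $g$. It shows that van der Geer's vanishing
and socle statements are true in cohomology for arbitrary cycles:
$$
P_k = 0 \quad (k<2g) , \qquad P_{2g} = \Q \cdot \lambda_1\dots\lambda_{g-1} .
$$
This applies, for example, to $\A_1\times\dots\times\A_1$ and to the Hilbert
modular varieties in $\A_g$. Dually, $\lambda_g$ is, up to a scalar, the only
cohomology class of degree at most $2g$ on $\Abar_g$ which vanishes on the
boundary (Corollary \ref{boundary}).

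\section{The square-integrable cohomology of $\A_g$}

From now on, Lie algebras are complexified, and cohomology has complex
coefficients unless otherwise indicated.

\subsection{Cohomological representations}
Let $G=\Sp_{2n}(\R)$, let $K=U(n)$, and let $\fg=\fk\oplus\fp$ be the Cartan
decomposition. The weights of the diagonal torus of $K$ on $\fp$ are
$\pm(\eps_i+\eps_j)$, $i\le j$.

Let $x\in\fk$ be a Hermitian matrix, with eigenvalues $x_1,\dots,x_n$. Let
$\fl$ be its centralizer in $\fg$, let $\fu$ be the sum of its positive
eigenspaces, and let $\fq=\fl\oplus\fu$. The centralizer of $x$ in $G$ is
$$
L = U(p_1,q_1) \times U(p_2,q_2) \times \dots \times \Sp_{2h}(\R) .
$$
Here $h$ is the number of vanishing $x_i$, while $p_j$ and $q_j$ count the
positive and negative $x_i$ having the $j$th largest absolute value. We call
the sequence $(p_j,q_j)$ the \emph{signature} of $\fq$, and the sequence
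$(p_j+q_j)$ its \emph{shape}.

Let $b=\dim(\fu\cap\fp)$, let $e$ be a generator of $\Lambda^b(\fu\cap\fp)$,
let $\delta$ be its weight, and let $m=\delta(x)$. Then $m$ is the largest
eigenvalue of $x$ on $\Lambda\fp$, and its eigenspace is
$e\wedge\Lambda(\fl\cap\fp)$.

Let $F$ be an irreducible finite-dimensional representation of $G$ in which the
top eigenspace of $x$ is a line, of weight $\nu$. There is an irreducible
unitary module $A_\fq(\nu)$ with the infinitesimal character of $F$, which
depends only on $F$ and the signature \cite{VZ}. It contains the $K$-type of
highest weight $\nu+\delta$ once, and the highest weights of its other
$K$-types are obtained from $\nu+\delta$ by adding weights of $\fu\cap\fp$.

Write $A_\fq=A_\fq(0)$ and $\Xi=\Lambda(\fl\cap\fp)^{L\cap K}$. The dual of
$\Xi$ is the algebra of invariant forms on the compact symmetric space
$$
X_L = \Gr(p_1,p_1+q_1) \times \Gr(p_2,p_2+q_2) \times \dots \times \LG_h ,
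$$
where $\LG_h$ is the Lagrangian Grassmannian of $\C^{2h}$. By \cite{VZ},
\begin{equation} \label{VZ}
H^\bull(\fg,K;A_\fq) = \Hom_K(\Lambda^\bull\fp,A_\fq) \cong H^{\bull-b}(X_L) .
\end{equation}
The isomorphism sends $c$ to the linear form $\xi\mapsto c(e\wedge\xi)$ on
$\Xi$, whose values lie in the highest weight line of the $K$-type $\delta$.
For $n=g$, the space $X_L$ has real dimension $2D-2b$, so \eqref{VZ} vanishes
above degree $2D-b$.

Denote by $\mu\in H^{2h}(X_L)$ the Euler class of the tautological bundle on
$\LG_h$. If $h>0$, the standard presentation of $H^\bull(\LG_h)$ shows that
\begin{equation} \label{mu}
\mu^2=0 , \qquad \ker\bigl( H^\bull(\LG_h) \to H^\bull(\LG_{h-1}) \bigr) =
(\mu) .
\end{equation}

\subsection{Arthur parameters} \label{arthur}
Fix integers $w_1>\dots>w_n>0$. Let $\CL(w)$ be the space of square-integrable
automorphic forms on $\Sp_{2n}(\Z)\backslash G$ with infinitesimal character
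$w$. A \emph{parameter} is a formal sum
$$
\psi = \pi_0[d_0] \boxplus \pi_1[d_1] \boxplus \dots \boxplus \pi_\ell[d_\ell] ,
$$
where $\pi_i$ is a self-dual cuspidal representation of $\PGL_{n_i}$ over $\Q$,
unramified at all primes, orthogonal if $d_i$ is odd and symplectic if $d_i$ is
even. Each eigenvalue of the infinitesimal character of $\pi_i$ is the centre
of a string of $d_i$ numbers spaced by $1$, and these strings are required to
partition $\{0,\pm w_1,\dots,\pm w_n\}$. We take the string containing $0$ to
belong to $\pi_0$. Then $n_0$ is odd and $d_0=2h+1$, while for $i\ge1$, $n_i$
is even and $n_id_i$ is divisible by $4$.

We use the following form of Arthur's theorem \cite{A}. The archimedean packets
are identified in \cite{AMR} with those of Adams and Johnson, and the case of
level one is worked out in \cite{CR,T} and \cite[Appendix]{HT}. All
$L$-functions are taken without their archimedean factors.
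\begin{enumerate}
\item[(A1)] We have $\CL(w)=\bigoplus_\psi\CL_\psi$, where $\CL_\psi$ is the
Hecke eigenspace with standard $L$-function
$$
\prod_{i=0}^\ell \prod_{j=1}^{d_i} L\bigl(s+\tfrac{d_i+1}{2}-j,\pi_i\bigr) .
$$
\item[(A2)] Consider the modules $A_\fq(\nu)$ with infinitesimal character $w$
whose shape is the sequence of lengths of the positive strings, read from the
top. There are $\epsilon_1,\dots,\epsilon_\ell\in\Z/2$, depending on $\psi$,
such that $\CL_\psi$ is the sum, with multiplicity one, of those for which
$$
\sum_{\text{strings $j$ of $\pi_i$}} q_j \equiv \epsilon_i \pmod{2} , \qquad
1\le i\le\ell .
$$
\end{enumerate}
We will not need the values of the $\epsilon_i$. Whatever they are, the
signatures which occur in $\CL_\psi$ satisfy
\begin{equation} \label{count}
\sum_{(p_j,q_j)} \prod_j \binom{p_j+q_j}{p_j} = 2^{n-h-\ell} .
\end{equation}

Now let $n=g$ and $w=(g,\dots,1)$. By Zucker's conjecture, proved in
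\cite{L,SS}, and by \cite{BC}, we have
$$
IH^\bull(\A_g^*) \cong \bigoplus_\psi H^\bull(\fg,K;\CL_\psi) ,
$$
compatibly with the maps to $H^\bull(\A_g)$. By the decomposition theorem,
$IH^\bull(\A_g^*)$ and $H^\bull(\Abar_g)$ have the same image in
$H^\bull(\A_g)$. Thus
\begin{equation} \label{pure}
P_k\otimes\C = \sum_\psi \operatorname{im} \bigl( H^{2D-k}(\fg,K;\CL_\psi) \to
H^{2D-k}(\A_g) \bigr) .
\end{equation}
We write $[d]$ for $\pi[d]$ when $\pi$ is the trivial representation of
$\PGL_1$. The parameter $[2g+1]$ corresponds to the constant functions, and
its contribution to \eqref{pure} consists of the tautological classes.

\section{Residues of Eisenstein series} \label{residues}

Let $P=MN$ be a standard maximal parabolic subgroup of $\Sp_{2g}$, with
$M=\GL_a\times\Sp_{2g-2a}$, and let $K_M=K\cap M(\R)$. Let $\rho$ be a
self-dual cuspidal representation of $\PGL_a$, and let $\sigma$ be an
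irreducible representation in the discrete spectrum of $\Sp_{2g-2a}$, both
unramified at all primes. Put $W=\rho_\infty\otimes\sigma_\infty$, and let
$I_s$ be the $(\fg,K)$-module obtained from $W\otimes|\det|^s$ by normalized
induction. As a $K$-module, $I_s$ is independent of $s$. The Eisenstein series
is a meromorphic family of homomorphisms
$$
E(s) : I_s \to C^\infty(\Sp_{2g}(\Z)\backslash G) ;
$$
see \cite{MW2,BL}.

Identify $\fp$ with $(\fm\oplus\fn)/\fk_M$. Evaluation at the identity of $G$
identifies the $(\fg,K)$-complex of $I_s$ with the
$(\fm\oplus\fn,K_M)$-complex of $W\otimes|\det|^s\delta_P^{1/2}$, where
$\delta_P$ is the modulus character \cite[Chapter III]{BW}. Its underlying
space is
$$
C^\bull = \Hom_{K_M}(\Lambda^\bull\fp,W) ,
$$
and its differential satisfies
\begin{equation} \label{ds}
d_s = d_{s_0} + (s-s_0) \, \alpha\wedge{} ,
\end{equation}
where $\alpha$ is the differential of the character $|\det|$ of $\GL_a$.

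The cuspidal components of the constant terms of $\sigma$ belong to
representations
\begin{equation} \label{cusp}
\rho_1|\det|^{t_1} \otimes \dots \otimes \rho_l|\det|^{t_l} \otimes \sigma_0 ,
\end{equation}
where $\rho_i$ is a unitary cuspidal representation of $\GL_{a_i}$, $t_i$ is
real, and $\sigma_0$ is a cuspidal representation of a symplectic group. We
call the numbers $t_i$ the \emph{exponents} of $\sigma$. Langlands's criterion
\cite[I.4.11]{MW2} states that an automorphic form is square-integrable if and
only if all of the partial sums $a_1t_1+\dots+a_jt_j$ are negative. Set
$$
\gamma(s) = \frac{L(s,\rho\times\sigma) \, L(2s,\rho,\Lambda^2)}
{L(s+1,\rho\times\sigma) \, L(2s+1,\rho,\Lambda^2)} .
$$

\begin{lemma} \label{global}
Let $s_0>0$ be a pole of $\gamma(s)$, and suppose that every exponent $t$ of
$\sigma$ satisfies $t<s_0-1$ and $t\ne-s_0$. Then $E(s)$ has a pole at $s_0$.
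Its leading Laurent coefficient $\Res$ is a nonzero homomorphism from $I_{s_0}$
to the square-integrable automorphic forms with standard $L$-function
$$
L(s+s_0,\rho) \, L(s-s_0,\rho) \, L(s,\sigma) .
$$
If $c\in C^\bull$ and $d_{s_0}c=0$, then the differential form
$\Res(\alpha\wedge c)$ on $\A_g$ is exact.
\end{lemma}
\begin{proof}
The cuspidal components of $E(s)$ are sums of intertwining operators applied to
those of the inducing datum (\cite[II.1.7]{MW2}, \cite{BL}). Each term is
obtained by inserting $\rho|\det|^s$ or $\rho|\det|^{-s}$ at some position
before $\sigma_0$ in a sequence \eqref{cusp}.

For a term of the first kind, the operator is a composition of operators for
general linear groups, which interchange $\rho|\det|^s$ and
$\rho_i|\det|^{t_i}$. These are holomorphic when $\operatorname{Re}s-t_i>1$
\cite{MW1}, and hence at $s_0$.

The terms in which $\rho|\det|^{-s}$ comes first are the cuspidal components
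of the image of the long intertwining operator. By the Gindikin--Karpelevich
formula, this operator is $\gamma(s)M_\infty(s)$, where $M_\infty(s)$ is the
archimedean intertwining integral. The latter is meromorphic on smooth vectors
\cite{VW}. It has no zeros, as one sees by applying it to functions supported
in the open Bruhat cell. These terms therefore have a pole at $s_0$. It cannot
cancel against the other terms, whose first exponent at $s=s_0$ is different
from $-s_0$.

Thus $E(s)=\sum_{j\ge-v}E_j\,(s-s_0)^j$, with $v\ge1$ and $\Res=E_{-v}\ne0$.
The leading coefficient commutes with $(\fg,K)$ and with the Hecke operators,
which gives its $L$-function. Only terms of the second kind contribute to it.
Inserting the exponent $-s_0$ leaves all partial sums negative, so its values
are square-integrable.

Finally, \eqref{ds} gives $dE(s)c=(s-s_0)E(s)(\alpha\wedge c)$. Comparing
coefficients, we find that $\Res(\alpha\wedge c)=dE_{1-v}c$.
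\end{proof}

The next lemma identifies the class of $\Res(\alpha\wedge c)$. Let $x\in\fk_M$
be Hermitian, with associated data $\fq$, $e$, $\delta$, $m$ and $\Xi$ for the
group $\Sp_{2g}(\R)$. Consider the following condition.
\begin{itemize}
\item[$(*)$] There is an irreducible $K_M$-submodule $W_0\subset W$ on which
the largest eigenvalue of $x$ is $m$, with multiplicity one. On every
$K_M$-type of $W/W_0$, the largest eigenvalue of $x$ exceeds $m$.
\end{itemize}
Under this condition, every $c\in C^\bull$ takes values in $W_0$, and
$c(e\wedge\xi)$ lies in the top eigenline of $W_0$, which we identify with
$\C$.

\begin{lemma} \label{local}
Assume $(*)$. Let $I_{s_0}\to A_{\tilde\fq}$ be a surjection, where $\tilde\fq$
has the same shape as $\fq$. Then $\tilde\fq$ and $\fq$ have the same
signature. Up to a nonzero scalar, the induced map
$C^\bull\to H^{\bull-b}(X_L)$ sends $c$ to the linear form
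$\xi\mapsto c(e\wedge\xi)$ on $\Xi$.
\end{lemma}
\begin{proof}
By Frobenius reciprocity, $x$ has an eigenvalue at least $m$ on every $K$-type
of $I_{s_0}$. For the first assertion, we may conjugate $x$ and $\tilde{x}$ so
that they are diagonal with non-increasing entries. Since the shapes agree, we
may choose $\tilde{x}$ so that the $|\tilde{x}_i|$ are a permutation of the
$|x_i|$. The $K$-type $\tilde\delta$ occurs in $I_{s_0}$, so
$\tilde\delta(x)\ge m$. This forces every weight of $\fp$ which is positive on
$x$ to be positive on $\tilde{x}$.

The weights $\pm2\eps_i$ show that $x_i$ and $\tilde{x}_i$ have the same sign
for all $i$. Suppose that $x\ne\tilde{x}$. Then for some $t>0$, the sets
$S=\{i:|x_i|\ge t\}$ and $\tilde{S}=\{i:|\tilde{x}_i|\ge t\}$ differ. They have
the same size, so we may choose $i\in S\setminus\tilde{S}$ and
$j\in\tilde{S}\setminus S$. Both sequences being monotone, $x_i$ and $x_j$ have
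opposite signs. Then $\eps_i+\eps_j$ takes nonzero values of opposite signs on
$x$ and $\tilde{x}$, which is a contradiction.

Now let $\kappa$ be the $K$-type $\delta$. The top eigenspace of $x$ on
$\kappa$ is a line, with eigenvalue $m$. A nonzero $K_M$-map $\kappa\to W$ has
image $W_0$, and so does not vanish on this line. It follows that $\kappa$
occurs exactly once in $I_{s_0}$, and that its top line is mapped injectively
both by evaluation at the identity and by the surjection to $A_\fq$. For
$\xi\in\Xi$, the vector $e\wedge\xi$ is a highest weight vector of type
$\kappa$, so the second assertion follows from \eqref{VZ}.
\end{proof}

\section{The vanishing of the Euler class}

In this section and the next two, $\psi$ denotes a parameter for $n=g$ and
$w=(g,\dots,1)$. We write $r=g-h$.

\begin{theorem} \label{euler}
Suppose that $\psi=[2h+1]\boxplus\pi_1[d_1]\boxplus\dots\boxplus
\pi_\ell[d_\ell]$, with $h\ge r/2+1$. For every summand $A_\fq$ of $\CL_\psi$,
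the ideal $(\mu)\subset H^\bull(X_L)$ maps to zero in $H^{\bull+b}(\A_g)$. In
particular, $A_\fq$ does not contribute to $P_k$ if $k<b+2h$.
\end{theorem}

When $r=0$, this is the relation $\lambda_g=0$.

\begin{proof}
The integer $r=\frac12\sum_{i\ge1}n_id_i$ is even, and $d_i\le r$ for $i\ge1$.
Let
$$
\psi' = [2h-1] \boxplus \pi_1[d_1] \boxplus \dots \boxplus \pi_\ell[d_\ell] .
$$
This is a parameter for $\Sp_{2g-2}$, with infinitesimal character
$(g,\dots,h+1,h-1,\dots,1)$. The corresponding finite-dimensional
representation has highest weight $(1^r,0^{h-1})$. We mark objects attached to
$\Sp_{2g-2}$ with a prime.

Choose a summand $A_{\fq'}(\nu)$ of $\CL_{\psi'}$, defined by a diagonal matrix
$x=(x_1,\dots,x_{g-1})$; thus $\nu=\sum_j\sgn(x_j)\eps_j$. Let $\sigma$ be the
automorphic representation which it generates. We apply Section
\ref{residues} with $a=1$ and $\rho$ trivial. Give the new coordinate the
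index $0$, and put $x_0=0$. Then $x$ defines a subalgebra $\fq$ of $\fg$ with
the same signature as $\fq'$.

\smallskip\noindent\emph{The residue at $s_0=h$.}
By (A1), $L(s,\sigma)$ contains the factor $\zeta(s-h+1)$. Its other factors,
and those of $L(s+1,\sigma)$, are absolutely convergent Euler products at
$s=h$. Thus $\gamma(s)$ has a pole there.

Fix a prime $p$. By (A1), $\sigma_p$ is a subquotient of the representation
induced from unramified characters $\chi_1,\dots,\chi_r$ of $\Q_p^\times$ and
the trivial representation of $\Sp_{2h-2}(\Q_p)$. The Jacquet--Shalika bound
for the Satake parameters of the $\pi_i$ shows that the real exponents of the
$\chi_j$ lie in $(-r/2,r/2)$. By the geometric lemma of Bernstein and
Zelevinsky, the characters in the Jacquet module of $\sigma_p$ along a Borel
subgroup are shuffles of the $\chi_j^{\pm1}$ with
$|\cdot|^{-(h-1)},\dots,|\cdot|^{-1}$. Comparing central characters, we see
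that each exponent $t$ of $\sigma$ is an average of real exponents of these
characters. Hence $-h<t<h-1$, and Lemma \ref{global} yields a nonzero
homomorphism $\Res:I_h\to\CL_\psi$.

The weights of $\fu\cap\fp$ are those of $\fu'\cap\fp'$, together with
$\sgn(x_j)(\eps_0+\eps_j)$ for $x_j\ne0$. Therefore $m=(\nu+\delta')(x)$, and
$(*)$ holds with $W_0$ the $K'$-type $\nu+\delta'$. By Lemma \ref{local} and
(A2), the image of $\Res$ is a summand $A_\fq$ of $\CL_\psi$.

We have shown that every signature which occurs for $\psi'$ occurs for $\psi$.
The sum \eqref{count} equals $2^{r-\ell}$ for both parameters, so the two sets
of signatures coincide. Every summand of $\CL_\psi$ is thus obtained by this
construction.

\smallskip\noindent\emph{Closed cochains.}
The nilradical is a Heisenberg algebra $\fn=V\oplus\fz$, where $V$ is the
standard representation of $\fg'$. The element $t\in\GL_1$ acts by $t$ on $V$
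and by $t^2$ on $\fz$, and $\delta_P^{1/2}=|t|^g$. Let $\zeta$ span $\fz^*$,
so that $d\zeta$ is a symplectic form on $V$, and let
$$
F = \bigl\{ \zeta\wedge\beta \mid \beta\in\Lambda^{2g-2-r}V^* ,\
d\zeta\wedge\beta=0 \bigr\} \subset \Lambda\fn^* .
$$
This is a space of cocycles of $\fn$. By the Lefschetz decomposition, it is
the irreducible $\fg'$-module of highest weight $(1^r,0^{h-1})$, and
$t\in\GL_1$ acts on it by $t^{-(2g-r)}$. Since $r$ is even, we obtain an
inclusion
$$
\Hom_{K'}(\Lambda\fp',\sigma_\infty\otimes F) \subset C^\bull .
$$

Every element $c$ of this subspace satisfies $d_hc=0$. Indeed, the differential
is a sum of three terms, coming from $\fn$, from the Lie algebra $\fa$ of
$\GL_1$, and from $\fg'$. The first vanishes because $F$ consists of cocycles.
The second vanishes because $h+g=2g-r$. The third vanishes because
$\sigma_\infty$ is unitary and has the infinitesimal character of the self-dual
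module $F$ \cite[II.3.1]{BW}. By Lemma \ref{global}, the class of
$\Res(\alpha\wedge c)$ in $H^\bull(X_L)$ maps to zero in $H^\bull(\A_g)$.

\smallskip\noindent\emph{Calculation of these classes.}
In the decomposition
$$
\fp = \fp' \oplus V \oplus (\fa\oplus\fz) ,
$$
the last two summands are the sums of the weight spaces
$\pm(\eps_0+\eps_j)$, $j>0$, and $\pm2\eps_0$ respectively. Let $V_0$ be the
kernel of $x$ on $V$, and let $V_+$ be the sum of its positive eigenspaces.
They have dimensions $2h-2$ and $r$. Choose generators $v_0$ and $v_+$ of their
top exterior powers, and generators $H$ of $\fa$ and $z$ of $\fz$. Then
$$
e = e'\wedge v_+ , \qquad \fl\cap\fp = (\fl'\cap\fp') \oplus V_0 \oplus \fa
\oplus \fz .
$$
For $\xi\in\Xi$, write the component of $\xi$ of top degree in
$V_0\oplus\fa\oplus\fz$ as $\xi'\wedge v_0\wedge H\wedge z$; here
$\xi'\in\Xi'$. The cochain $\alpha\wedge c$ has degree $2$ in $\fa\oplus\fz$,
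and degree $2g-2-r=r+(2h-2)$ in $V$. Only this component of $\xi$ can
therefore contribute, and up to a nonzero factor,
\begin{equation} \label{value}
(\alpha\wedge c)(e\wedge\xi) = \bigl\langle c(e'\wedge\xi') , z\wedge
v_+\wedge v_0 \bigr\rangle .
\end{equation}

The vector $z\wedge v_+\wedge v_0$ defines an element $\phi\in F^*$ of weight
$\nu$. It is nonzero: in a symplectic weight basis, the dual monomial contains
at least one member of each dual pair, and hence lies in $F$. The vectors
$(e'\wedge\xi')\otimes\phi$ lie in the top eigenspace of $x$ on
$\Lambda\fp'\otimes F^*$, and $L'\cap K'$ acts on them by the character
$\nu+\delta'$. They are thus highest weight vectors of type $W_0$. As $c$
varies, the right-hand side of \eqref{value} consequently runs through all
linear forms in $\xi'$.

By Lemma \ref{local}, every linear form on $\Xi$ which factors through
$\xi\mapsto\xi'$ maps to zero in $H^\bull(\A_g)$. Under Poincar\'e duality,
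which is contraction with the volume element, $\xi\mapsto\xi'$ becomes the
restriction of invariant forms from $X_L$ to $X_{L'}$. By \eqref{mu}, its
kernel is $(\mu)$. The linear forms in question are therefore the classes
orthogonal to $(\mu)$. These include $(\mu)$ itself, since $\mu^2=0$.

The last assertion follows because $H^\bull(X_L)/(\mu)$ vanishes above degree
$2D-2b-2h$.
\end{proof}

\section{The contribution of a cusp form of weight $2g$}

Let $f$ be a cuspidal eigenform of weight $2g$ for $\SL_2(\Z)$, so that
$g\ge6$, and let $\pi$ be the associated representation of $\PGL_2$. We have
$L(s,\pi)=L(f,s+g-\frac12)$. The Euler product and the functional equation
show that
\begin{equation} \label{Lvalue}
L(f,2g-2) \ne 0 , \qquad L(f,2) \ne 0 .
\end{equation}

\begin{theorem} \label{elliptic}
Let $\psi=[2g-3]\boxplus\pi[2]$. Then $\CL_\psi$ is a single module $A_\fq$,
with $X_L=\mathbb{P}^1\times\LG_{g-2}$ and $b=2g-2$. The image of its
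cohomology in $H^\bull(\A_g)$ is a quotient of $H^{\bull-2g+2}(\LG_{g-3})$. In
particular, $\psi$ does not contribute to $P_k$ if $k<4g-4$.
\end{theorem}
\begin{proof}
Here $h=g-2$. We apply Section \ref{residues} with $a=2$, $\rho=\pi$, $\sigma$
the trivial representation of $\Sp_{2h}$, and $s_0=\frac12$. The exponents of
$\sigma$ are $-h,\dots,-1$, and
$$
\gamma(s) = \frac{L(s-h,\pi)}{L(s+h+1,\pi)} \, \frac{\zeta(2s)}{\zeta(2s+1)} .
$$
Since $L(\frac12-h,\pi)=L(f,2)\ne0$, this function has a pole at $s_0$. Lemma
\ref{global} gives a nonzero homomorphism $\Res:I_{1/2}\to\CL_\psi$.

We have $K_M=O(2)\times U(h)$. Let $x$ be the Hermitian generator of the Lie
algebra of $O(2)$, with eigenvalues $(1,0,\dots,0,-1)$. Then
$$
L=U(1,1)\times\Sp_{2h}(\R) , \qquad b=2g-2 , \qquad m=2g .
$$
The eigenvalues of $x$ on $\pi_\infty$ are $\pm2g,\pm(2g+2),\dots$, each with
multiplicity one, so $(*)$ holds. By Lemma \ref{local}, the signature $(1,1)$
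occurs in $\CL_\psi$. By (A2), the signatures $(2,0)$ and $(0,2)$ then do not.

The space $\fl\cap\fp$ is the sum of the tangent space of $\LG_h$ and a plane.
This plane is spanned by the centre of $\mathfrak{gl}_2$ and by the
$O(2)$-invariant line in the centre of $\fn$. Its dual has a basis
$\alpha,\zeta$. Evaluation on $e\wedge\Lambda(\fl\cap\fp)$ gives an isomorphism
$$
C^{\bull+b} \cong \Lambda(\alpha,\zeta) \otimes H^\bull(\LG_h) ,
$$
compatible with multiplication by $\alpha$. By Lemma \ref{local}, $\Res$ maps
the even part of $C^\bull$ isomorphically onto
$H^\bull(\mathbb{P}^1\times\LG_h)$, and $\alpha\wedge\zeta$ corresponds to a
generator $\eta$ of $H^2(\mathbb{P}^1)$.

Now $\Res$ is a chain map to a complex with zero differential. It follows that
$d_{1/2}$ vanishes on the odd part of $C^\bull$, and in particular on
$\zeta\otimes H^\bull(\LG_h)$. By Lemma \ref{global}, the ideal $(\eta)$ maps
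to zero in $H^\bull(\A_g)$. By Theorem \ref{euler}, so does $(\mu)$. The
quotient by $(\eta,\mu)$ is $H^\bull(\LG_{g-3})$, and its top degree, shifted
by $b$, is
$$
(2g-2)+(g-2)(g-3) = 2D-(4g-4) . \qedhere
$$
\end{proof}

\section{The pure cohomology in high degree}

\begin{theorem} \label{main}
If $k\le2g$, or if $k<\min\bigl(4g-4,\frac14g(g+2)\bigr)$, then every class in
$P_k$ is tautological.
\end{theorem}
\begin{proof}
For $g\le5$, the only parameter is $[2g+1]$. For $g=6$ there is one other,
namely $[9]\boxplus\pi[2]$, where $\pi$ comes from the cusp form of weight $12$
\cite[Appendix]{HT}. It is covered by Theorem \ref{elliptic}. We may thus
assume that $g\ge7$, in which case the first hypothesis implies the second.

Suppose that a summand $A_\fq$ of $\CL_\psi$ contributes to \eqref{pure}, with
$r>0$. Then $k\ge b$. Since $\sum_jp_jq_j\le r^2/4$, we have
$$
b = D - \tfrac12h(h+1) - \sum_j p_jq_j \ge \bigl(g+\tfrac12\bigr) r -
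\tfrac34r^2 .
$$
The right-hand side is concave in $r$. If $5\le r\le g$, the integer $b$ is
therefore at least $\min\bigl(5g-16,\frac14g(g+2)\bigr)$. But $5g-16\ge4g-4$
for $g\ge12$, and $5g-16\ge\frac14g(g+2)$ for $7\le g\le12$. This contradicts
our hypothesis on $k$, so $r\le4$ and $h\ge3$.

If $n_0\ge3$, we would have $r\ge2h+1\ge7$. Hence $\pi_0$ is trivial and $r$
is even.

If $r=4$, then $b\ge4g-10$, and Theorem \ref{euler} shows that
$$
k \ge b+2h \ge 6g-18 \ge 4g-4 .
$$

If $r=2$, then $\psi=[2g-3]\boxplus\pi_1[d_1]$, with $(n_1,d_1)=(4,1)$ or
$(2,2)$. In the first case, $\pi_1$ is an orthogonal representation of
$\PGL_4$ with infinitesimal character $(\pm g,\pm(g-1))$. By \cite{CR}, such a
representation is the tensor product of cusp forms for $\SL_2(\Z)$ of weights
$2g$ and $2$, and so does not exist. In the second case, $\pi_1$ comes from an
eigenform of weight $2g$, and Theorem \ref{elliptic} shows that $k\ge4g-4$.

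Thus only the parameter $[2g+1]$ contributes to $P_k$.
\end{proof}

\begin{corollary}
Let $Z$ be an algebraic cycle on $\A_g$. If $\dim Z\le g$, or if $g\ge13$ and
$\dim Z\le2g-3$, then $[Z]=\taut(Z)$ in $H^\bull(\A_g,\Q)$.
\end{corollary}
\begin{proof}
For $g\ge13$, we have $\frac14g(g+2)>4g-4$. The class of $Z$ is thus
tautological, and it equals $\taut(Z)$ by Section \ref{taut}.
\end{proof}

\begin{corollary} \label{boundary}
For $k$ as in Theorem \ref{main}, a class in $H^k(\Abar_g,\Q)$ vanishes on the
boundary if and only if it is the product of $\lambda_g$ and a polynomial in
the classes $\lambda_i$.
\end{corollary}
\begin{proof}
The classes which vanish on the boundary form the image of $H^k_c(\A_g,\Q)$.
By Poincar\'e duality, this image is the dual of $P_k$. It contains the
multiples of $\lambda_g$: these vanish on a resolution of the boundary by
\cite{CMOP}, and hence on the boundary itself by \cite{D}. Since $P_k$ is
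tautological and \eqref{pairing} is perfect, the products of $\lambda_g$ with
polynomials in the $\lambda_i$ span the dual of $P_k$.
\end{proof}

\section{A cycle of dimension $2g-2$}

Suppose that $g=6$ or $g\ge8$, so that there is a cuspidal eigenform $f$ of
weight $2g$. We use $f$ to detect the product locus near the boundary stratum
$\A_{g-2}$ of $\A_g^*$.

\begin{theorem} \label{sharp}
Let $y$ be a polynomial in the classes $\lambda_i$ whose image in
$R^\bull(\A_{g-2})$ is nonzero. Then $[\A_1\times\A_{g-1}]\,y$ is not
tautological in $H^\bull(\A_g,\Q)$. This applies in particular to
$y=\lambda_1\dots\lambda_{g-3}$, for which the cycle has dimension $2g-2$.
\end{theorem}
\begin{proof}
Let $h=g-2$, and let $P=MN$ be the parabolic subgroup with
$M=\GL_2\times\Sp_{2h}$. The Siegel upper half space decomposes as
$$
\HH_g \cong N(\R) \times \R_{>0} \times \HH_1 \times \HH_h .
$$
Here $\R_{>0}\times\HH_1$ is the space of positive definite binary forms, with
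the diagonal forms lying over the imaginary axis. Let
$$
\Gamma = \bigl(\SL_2(\Z)\times\Sp_{2h}(\Z)\bigr) \ltimes N(\Z) , \qquad
Y=\Gamma\backslash\HH_g .
$$
There are natural maps $j:Y\to\A_g$ and $p:Y\to\A_h$. The fibres of $p$ have
real dimension $4g-2$. The pullback of the Hodge bundle by $j$ is an extension
of a flat bundle of rank $2$ by the pullback of the Hodge bundle by $p$, so
$j^*\lambda_i=p^*\lambda_i$.

We will construct a closed $2g$-form $\Omega$ on $Y$, with support proper over
$\A_h$, such that
\begin{equation} \label{period}
p_*\bigl( j^*[\A_1\times\A_{g-1}] \wedge \Omega \bigr) \ne 0 \quad\text{in
$H^0(\A_h)$.}
\end{equation}
This suffices. The map $p_*(j^*(-)\wedge\Omega)$ is linear over the classes
$\lambda_i$. It annihilates the tautological classes, because $p_*\Omega=0$
for reasons of degree. By \eqref{period}, it sends $[\A_1\times\A_{g-1}]\,y$
to a nonzero multiple of $y$.

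Write $\fn^*=(V\otimes U)\oplus\Sym^2U$, where $V$ and $U$ are the standard
representations of $\Sp_{2h}$ and $\SL_2$. Let $u_1,u_2$ be a weight basis of
$U$, let $\zeta_{ij}=u_iu_j$, and let $v$ generate
$\Lambda^{2h}(V\otimes u_1)$. The differential vanishes on $V\otimes U$, and
$d\zeta_{ij}$ lies in $(V\otimes u_i)\wedge(V\otimes u_j)$. Hence
$\zeta_{11}\wedge\zeta_{12}\wedge v$ is closed. It is invariant under
$\Sp_{2h}$, and is a highest weight vector of weight $2g-2$ for $\SL_2$. We
obtain an equivariant map
$$
\Phi : \Sym^{2g-2}U \to \Lambda^{2g-2}\fn^* , \qquad \Phi(u_1^{2g-2}) =
\zeta_{11}\wedge\zeta_{12}\wedge v ,
$$
whose values are closed left-invariant forms on $N(\R)$. Applying the lowering
operator gives
\begin{equation} \label{lower}
(2g-2) \, \Phi(u_1^{2g-3}u_2) \equiv \zeta_{11}\wedge\zeta_{22}\wedge v
\pmod{\zeta_{12}} .
\end{equation}

The $1$-form $f(\tau)(\tau u_1+u_2)^{2g-2}\,d\tau$ on $\HH_1$ is closed and
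$\SL_2(\Z)$-equivariant. Near the cusp, it has an equivariant primitive which
decays exponentially. Subtracting the differential of a cut-off of this
primitive, we obtain a form $\omega$ with compact support modulo $\SL_2(\Z)$
and with the same integral along the imaginary axis. Choose a compactly
supported $1$-form $\chi$ on $\R_{>0}$ with integral $1$, and set
$$
\Omega = \chi \wedge \Phi(\omega) .
$$

We evaluate \eqref{period} on the fibre over a very general point $B\in\A_h$,
with period matrix $\tau_B$. The result does not depend on $\chi$. Moving the
support of $\chi$ to infinity, we may assume that the support of $\Omega$ in
this fibre maps into as small a neighbourhood of $B\in\A_g^*$ as we please.
Since $B$ is simple, its only preimage in $\A_1^*\times\A_{g-1}^*$ is
$(\infty,B)$. Moreover, points of $\HH_g$ which are close to $\tau_B$ in the
Satake topology are equivalent under $\Sp_{2g}(\Z)$ only if they are equivalent
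under the stabilizer of $\tau_B$. This stabilizer lies in the group generated
by $\Gamma$ and $\operatorname{diag}(1,-1)\in\GL_2(\Z)$, and the latter element
preserves
$$
\HH_{g-1}\times\HH_1 = N_0(\R) \times \R_{>0} \times i\R_{>0} \times \HH_h .
$$
Here $N_0$ is the subgroup whose Lie algebra is annihilated by $\zeta_{12}$ and
$V\otimes u_2$. Near $\tau_B$, the preimage of the product locus is therefore
the $\Gamma$-orbit of this submanifold, which is transverse to the fibres of
$p$.

By \eqref{lower}, $\Phi(u_1^{2g-3}u_2)$ restricts to a volume form on
$N_0(\R)$. The other monomials have different weights, so their images restrict
to zero. Thus \eqref{period} is a nonzero multiple of
$$
\int_0^\infty f(it) \, t^{2g-3} \, dt = \frac{(2g-3)!}{(2\pi)^{2g-2}} \,
L(f,2g-2) ,
$$
which does not vanish by \eqref{Lvalue}.
\end{proof}

\begin{corollary} \label{six}
The pure cohomology $\bigoplus_kP_k$ of $\A_6$ has a basis consisting of the
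$32$ square-free monomials in $\lambda_1,\dots,\lambda_5$ and the products of
$[\A_1\times\A_5]$ with the $8$ square-free monomials in
$\lambda_1,\lambda_2,\lambda_3$.
\end{corollary}
\begin{proof}
These classes are linearly independent by Theorem \ref{sharp}. By Theorem
\ref{elliptic}, the one parameter other than $[13]$ contributes a space of
dimension at most $\dim H^\bull(\LG_3)=8$.
\end{proof}

\end{document}
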